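# The smooth structure of an open algebraic surface and its logarithmic Kodaira dimension

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Tyurin [Ty] proved by means of Spin-polynomials that an algebraic surface diffeomorphic to $\mathbb{CP}^2$, $F_1$ or $S^2\times S^2$ is rational. These are cases of the Van de Ven conjecture, that the smooth structure of a compact complex surface determines its Kodaira dimension. Its proof was completed by Friedman and Qin [F-Q] and by Pidstrigach [P]. Seiberg–Witten theory then showed that the canonical class of the minimal model is itself invariant up to sign ([F-M], [Br]). In this paper we remove the hypothesis of compactness.

Let $U=X\setminus D$ be a smooth quasi-projective complex surface, where $X$ is smooth and projective and $D$ has normal crossings. The Iitaka dimension $\kappa(U)$ and the volume $\operatorname{vol}(U)$ of $K_X+D$ depend only on $U$. So does the *core* of $U$, the compact oriented 4-manifold
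$$X\setminus\operatorname{int}\mathcal N(D),\tag{0.1}$$
where $\mathcal N$ denotes a regular neighbourhood. The components of $\partial\mathcal N(D)$, with their boundary orientation, are the *ends* of $U$. A connected curve is *big* if it supports a divisor of positive square. All diffeomorphisms below preserve orientation.

**Theorem 0.1.** *Let $U$ and $U'$ be smooth quasi-projective surfaces with diffeomorphic cores. Then $\operatorname{vol}(U)=\operatorname{vol}(U')$. Moreover $\kappa(U)=\kappa(U')$, unless, up to interchanging the surfaces, both of the following hold:*

1. *$\kappa(U)=0$ and $\kappa(U')=-\infty$;*
2. *for suitable completions, some end is filled in $X$ by a big cycle of rational curves, and in $X'$ by an elliptic curve of square zero or by a curve with the normal crossing graph of an additive Kodaira fibre.*

Thus the conditions $\kappa=1$ and $\kappa=2$ are always invariant. The exception does occur, as Serre's pair $(\mathbb C^*)^2$, $E\times\mathbb C$ shows. It never occurs for the smooth locus of a normal projective surface, so we obtain the Van de Ven conjecture for singular surfaces (section 6). We also prove that the positive part of $K+\Delta$ is a smooth invariant of any pair $(X,\Delta)$ (Theorem 1.1). We make no claim about diffeomorphisms which are given only between the interiors of the cores.

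The closest earlier results on open surfaces are symplectic. McLean [McL] proved the symplectic invariance of $\kappa$ for acyclic affine surfaces. Li and Zhang [L-Z] defined a Kodaira dimension relative to disjoint symplectic surfaces and studied it under symplectic sums, an idea which we use in section 5; see also [L-N]. Our treatment of the ends rests on Neumann's plumbing calculus [N]. For links of singularities, Lemma 2.1 is essentially due to Popescu-Pampu [PP].

## 1. $Spin^{\mathbb C}$-structures and pairs

Let $\Delta$ be an effective $\mathbb Q$-divisor. If $K+\Delta$ is pseudo-effective, we write
$$K+\Delta=P+N\tag{1.1}$$
for its Zariski decomposition. For $\Delta=D$, pseudo-effectivity is equivalent to $\kappa(U)\ge0$. Then $P$ is semiample, $\operatorname{vol}(U)=P^2$, and $\kappa(U)$ is the numerical dimension of $P$ ([Ka 2], [Fu]).

On a Kähler surface the $Spin^{\mathbb C}$-structure $-K$ has Seiberg–Witten invariant $\pm1$. If $-K+2L$ has non-zero invariant, then $L$ is the class of an effective divisor, possibly zero. For $b_2^+=1$ the invariants are taken in the Taubes chamber, which depends only on the component of the positive cone containing the Kähler classes ([Wi], [F-M], [O-T]).

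Conjugating the complex structure changes the signs of $K$, of effective classes and of Kähler classes. Hence, if $f:X\to X'$ is a diffeomorphism and $\varphi=\pm f_*$ on real cohomology, then
$$K'-\varphi(K)\ \text{ is effective}.\tag{1.2}$$
This holds for both signs if $p_g>0$, and for the sign which matches the positive cones if $p_g=0$.

**Lemma 1.1.** *Put $\Theta=\Delta-\min(\Delta,N)$. Then*
$$P=K+\Theta-\sum b_ie_i,\qquad 0<b_i\le1,\tag{1.3}$$
*where the $e_i$ are the exceptional classes of a sequence of blow-downs of components of $N$.*

**Proof.** We have $K+\Theta=P+N_1$, where $0\le N_1\le N$ has no component in common with $\Theta$. If $N_1\ne0$, it has a component $e$ with $(K+\Theta)e=N_1e<0$. Since $\Theta e\ge0$, this is a $(-1)$-curve and $b=1-\Theta e$ lies in $(0,1]$. If $\pi$ contracts $e$, then $\pi^*\pi_*(K+\Theta)=K+\Theta-be$. Continue with $\pi_*\Theta$ and $\pi_*N_1$. ∎

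**Theorem 1.1.** *Let $\Delta=\sum\delta_jD_j$ and $\Delta'=\sum\delta_jD'_j$ be effective $\mathbb Q$-divisors on smooth projective surfaces $X$ and $X'$. Let $f:X\to X'$ be a diffeomorphism with $f_*[D_j]=\pm[D'_j]$ for each $j$. Then $K+\Delta$ is pseudo-effective if and only if $K'+\Delta'$ is, and in that case $f_*P=\pm P'$.*

**Proof.** Let $K+\Delta$ be pseudo-effective. The reflections in the $e_i$ are induced by diffeomorphisms. So (1.2) remains true with $K$ replaced by any $K-2\sum_{i\in J}e_i$, and, by convexity, by $K-\sum b_ie_i$. The class $\Delta'-\varphi(\Theta)$ is effective, whatever the signs in the hypothesis. Adding, we find that $K'+\Delta'-Q$ is effective for $Q=\varphi(P)$.

Thus $Q$ is a divisor class with $Q^2\ge0$. We may assume that it lies in the closed positive cone: for $p_g=0$ it does, and for $p_g>0$ we can choose the sign. Hence $K'+\Delta'$ is pseudo-effective and $P'^2\ge\operatorname{vol}(Q)\ge P^2$. By symmetry $P'^2=P^2$.

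Adding components of $N'$ to an ample class, we get a nef and big class $A$ orthogonal to $N'$. Then
$$P'^2\ge P'Q,\qquad AP'\ge AQ .$$
By the Hodge index theorem $Q=\lambda P'$ with $0\le\lambda\le1$. The same statement for $f^{-1}$ gives $Q=P'$. ∎

## 2. Plumbings

A *configuration* $G$ in an oriented 4-manifold is a finite union of immersed closed surfaces, possibly non-orientable, with transverse double points. The *weight* of a component is its normal Euler number. Its *valence* is the number of its branches through double points.

A sphere of valence at most 2 is *linear*; all other components are *branching*. A *twig* is a chain of linear components which is free at one end and attached to a branching component at the other. A *star* is an embedded branching component with its twigs. A *fork* is a sphere of valence 3 carrying two twigs, each a single $(-2)$-sphere.

Blowing up $G$ means blowing up a point of $G$ and taking the total transform. We call $G$ *minimal* if it has no embedded linear $(-1)$-sphere of positive valence.

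**Definition 2.1.** A connected configuration is *normal* if it is a single $(-1)$-sphere, or if

- (i) embedded linear components have weight $\le-2$, and a nodal linear component has weight $\le1$;
- (ii) no component is an $\mathbb{RP}^2$ of valence $\le1$;
- (iii) no fork of weight $-1$ meets another branching component.

We use the following facts about orientable 3-manifolds ([Wa], [J], [Sc], [B-O], [McC]).

- The minimal (JSJ) system of tori in an irreducible manifold is unique up to isotopy.
- A Seifert fibration of a manifold with boundary is unique up to isotopy, except on the solid torus, on $T^2\times I$, and on the twisted $I$-bundle over the Klein bottle. The last has exactly two, one over a disc and one over a Möbius band.
- A Seifert fibration of a closed aspherical manifold which is not flat is unique up to isotopy. On a flat manifold the same holds among fibrations over a sphere, since their fibre generates the centre of $\pi_1$.
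- The fibration of a torus bundle with $b_1=1$ is unique up to isotopy, and its diffeomorphisms are isotopic to fibrewise affine ones.
- Diffeomorphisms between spherical manifolds are isotopic to isometries.

Let $G$ be normal and $Y=\partial\mathcal N(G)$. A chain gives a lens space and a star gives a Seifert manifold. A cycle gives a torus bundle, which is a Sol manifold exactly when some weight is $\le-3$.

In all other cases cut $Y$ along one torus for each chain, possibly empty, between branching components. The pieces are Seifert fibred with incompressible boundary. The fibres on the two sides of a torus differ, because the chain has non-zero determinant. By (ii), only the piece of a fork has a second fibration. Let the fork have weight $-b$, and let the chain leaving it have weights $-b_1,\dots,-b_k$. The second fibration matches the fibration over the next branching component exactly when the continued fraction $[b-1,b_1,\dots,b_k]$ vanishes. This forces $k=0$ and $b=1$, which (iii) forbids.

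So we have found the JSJ tori, unless $G$ consists of two forks joined by a chain and their second fibrations match. In that case $Y$ is a circle bundle over the Klein bottle.

**Definition 2.2.** An oriented 3-manifold is *exceptional* if it is flat, or a circle bundle over the Klein bottle, or a circle bundle of positive Euler number over the torus.

By this discussion the normal configurations with exceptional boundary are:

- (a) a torus of weight $\ge0$;
- (b) a cycle with no weight $\le-3$;
- (c) a star centred at a sphere, with flat boundary;
- (d) two matching forks;
- (e) a Klein bottle;
- (f) an $\mathbb{RP}^2$ of weight $-1$ with two twigs, each a single $(-2)$-sphere.

We have $b_1(Y)=1$ in (c), (d), (e), and $b_1(Y)=0$ only in (f). No negative definite complex curve is on this list. The semidefinite complex curves on it are those with the graphs of Kodaira fibres. We call the types $I_n$, $n\ge0$, *unipotent*; they fall under (a) and (b). The *additive* types fall under (c) and, for $I_n^*$ with $n\geq 1$, under (d).

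**Lemma 2.1.** *Let $G,G'$ be normal and let $h:Y\to Y'$ be a diffeomorphism. Assume that $Y$ is not exceptional, or that $G,G'$ are both tori of positive weight, or that both are additive. Then $h$ extends to a diffeomorphism $(\mathcal N(G),G)\to(\mathcal N(G'),G')$.*

**Proof.** Let first $\pi_1(Y)$ be finite. Then $Y=\pm S^3/\Gamma$ and $Y'=\pm S^3/\Gamma'$ with $\Gamma,\Gamma'\subset U(2)$, and we may take $h$ to be an isometry. For chains both signs are positive. For stars the signs agree, since $\Gamma$ has non-cyclic image in just one factor of $SO(4)/{\pm1}$.

The $\Gamma$-invariant orthogonal complex structures on oriented $\mathbb R^4$ are either $\pm J$, or a sphere on which an $SU(2)$ commuting with $\Gamma$ is transitive. So $h$ is isotopic to a unitary or antiunitary map. For chains it lifts to the resolution $\mathcal N(G)$ of the cone over $Y$, and we are done. For stars it preserves the Seifert fibrations.

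If $\pi_1(Y)$ is infinite, the facts above allow us to assume that $h$ preserves the cutting tori and the fibrations over the branching components. For $I_n^*$ we use that $Y$ is a Nil manifold with a unique separating incompressible torus. It lies over the unique separating essential curve of the Klein bottle.

Consider a maximal chain with weights $-b_1,\dots,-b_k$. Its meridians give classes $u_0,\dots,u_{k+1}\in H_1(T^2)$ with
$$u_{i-1}+u_{i+1}=b_iu_i .\tag{2.1}$$
Here $u_0$ and $u_{k+1}$ are the adjacent Seifert fibres; for a twig, $u_{k+1}$ is the class which bounds in the solid torus. As $b_i\ge2$, the $u_i$ are the lattice points on the compact boundary of the convex hull of the non-zero lattice points in the cone spanned by $u_0,u_{k+1}$. The two lines and the orientation of $Y$ determine this cone up to sign. For a Sol cycle the same holds with the eigenlines of the monodromy. Hence $h$ preserves all these sequences up to sign.

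We can therefore make $h$ linear on the thickened tori and solid tori, and a map of $O(2)$-bundles on the rest. It then extends torically over the neighbourhoods of the chains and radially over the remaining disc bundles. ∎

Two sequences of blow-ups of one configuration have a common refinement. So the lemma also applies to blow-ups of $G$ and $G'$, after further blow-ups on both sides.

## 3. Closures of algebraic surfaces

A smooth rational curve of square zero will be called a *0-curve*. It is a fibre of a $\mathbb P^1$-fibration $p:X\to C$. A fibre contained in $D$ is *full*.

If a 0-curve in $D$ has valence 2, elementary transformations change the weights around it by
$$(a,0,b)\ \leadsto\ (a\pm1,0,b\mp1).\tag{3.1}$$
If it has valence 1, they change the weight of its neighbour $B$ arbitrarily. In this case $B$ is a section, and Neumann's splitting formula [N] gives for the end
$$Y=\#^{2g(B)}(S^1\times S^2)\ \#\ Y_1\#\cdots\#Y_l,\tag{3.2}$$
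where the $Y_i$ are the boundaries of the other branches of $D$ at $B$. A full fibre gives $Y_i=S^1\times S^2$. Any other branch is negative definite, and gives $S^3$ only if it contracts to a smooth point [Mu]. A 0-curve of valence 0 has end $S^1\times S^2$.

**Lemma 3.1.** *Let $\kappa(U)\ge0$. Then all ends are irreducible. If a connected component $D_0$ of $D$ has exceptional end, then $P$ is orthogonal to every curve in $D_0$.*

**Proof.** Take $D$ minimal. Suppose that a twig, or a component of $D$ which is a chain, has a weight $\ge0$. Blow-ups and (3.1) then produce a 0-curve $F$ of valence $\le1$, and $(K+D)F<0$, which is impossible. So an end is a lens space, a torus bundle, an irreducible Seifert manifold, or a union of Seifert pieces along incompressible tori. All of these are irreducible.

If the end is exceptional, its fundamental group is virtually nilpotent. So the base orbifold of the piece over any branching curve $B$ has $\chi^{orb}(B)\ge0$.

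Let $\beta$ be the divisor supported on the twigs of $D_0$ for which $K+D-\beta$ is orthogonal to their components. Negative definiteness of the twigs gives $\beta\le N$. By adjunction, $(K+D-\beta)B$ equals $-\chi^{orb}(B)$ for branching $B\subset D_0$ and $0$ for linear $B$. If $B\subset N$, then $PB=0$. Otherwise $0\le PB\le(K+D-\beta)B\le0$. ∎

**Definition 3.1.** A *closure* of $U$ is a closed oriented 4-manifold $Z$ with a configuration $G$ such that $Z\setminus\operatorname{int}\mathcal N(G)$ is the core of $U$. It is *normal* if each connected component of $G$ is a blow-up of a normal configuration.

Besides the projective closures $(X,D)$ we need a second kind. It is the 4-dimensional form of Neumann's absorption moves.

Suppose that $p:X\to C$ is a $\mathbb P^1$-fibration with a full fibre, and that the horizontal part $B$ of $D$ has degree 2. By blow-ups we make $B$ smooth and the crossings simple. By modifications inside $D$ we make each full fibre either a 0-curve transverse to $B$, or a chain $(-2,-1,-2)$ whose middle curve meets $B$.

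Around a full fibre of the first type, replace $D^2\times S^2$ by $S^1\times D^3$, and the two discs of $B$ by the annulus $S^1\times(\text{diameter})$. A neighbourhood of a fibre of the second type is the resolution of the quotient of $D^2\times S^2$ by $(t,z)\mapsto(-t,1/z)$. There we make the quotient replacement, which inserts a Möbius band.

The result $(Z,G)$ is the *folded closure*. Here $G$ consists of a connected surface $\Sigma$ made from $B$, and of the components of $D$ in the fibres which are not full. If these fibres are all irreducible, the Mayer–Vietoris sequence gives $H_2(Z)=0$. So in general
$$H_2(Z)=\langle-1\rangle^{n},\tag{3.3}$$
with a basis formed by the exceptional classes of the blow-ups in these fibres. The class of a fibre becomes zero. The components of $G$ other than $\Sigma$ are linearly independent spheres.

**Theorem 3.1.** *If all ends of $U$ are irreducible, then $U$ has a normal closure which is projective or folded.*

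**Proof.** Take $D$ minimal. If it satisfies (i) and (iii), we are done.

If (i) fails, blow-ups give a linear 0-curve in $D$. Its valence is not 0. If its valence is 1, then by (3.2) its neighbour $B$ is rational and, after contractions, has at most one other branch. We can then make $B$ a 0-curve of valence 2. So we can always fold along a fibration with a smooth full fibre.

If (i) holds and (iii) fails, the offending fork with its twigs is a full fibre, and we fold along its fibration.

Contract $G$ to a minimal configuration. We can have $\Sigma=\mathbb{RP}^2$ only if that fork is the only full fibre. Then we take the fold of the minimal $D$. Since $B$ was branching, $\Sigma$ has valence $\ge2$. Thus (ii) holds.

If $\Sigma$ is not a sphere, it is never contracted and the spheres remain independent in a negative definite lattice. This gives (i) and (iii).

Let $\Sigma$ be a sphere. By (3.3), a class of square zero is zero. A fork violating (iii) would support such a class meeting its neighbour non-trivially, so (iii) holds. Linear embedded spheres have weight $\le0$. A nodal one has weight $\le2$, and weight 2 arises only by contraction from a cycle $(0,-1)$. So (i) can fail only if at some stage there is an embedded linear sphere of weight 0. It is null-homologous and not isolated, so it meets one component $y$ twice.

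In this case $G$ has a cycle, and the cycle minus $y$ contains $\Sigma$, by independence of the other components. Contract first the trees attached to this part of the cycle. They are vertical curves of $X$. What remains is a chain $(L,a+b,R)$ which contracts to $(0)$, where $L,R$ are strings of weights. In $X$ it reads $(L,a,0,b,R)$. By (3.1) and contractions,
$$(L,a,0,b,R)\leadsto(0,0,L,a+b,R)\leadsto(0,k,0).$$
The two outer 0-curves are disjoint and have valence 2, so they are full fibres of one fibration. Folding along it gives a surface $\Sigma$ which is not a sphere. ∎

## 4. Folded surfaces

**Theorem 4.1.** *If $U$ and $U'$ have folded closures which are diffeomorphic as pairs, then $\kappa(U)=\kappa(U')$.*

We first compute $\kappa$. Every reducible fibre contains a $(-1)$-curve $e$ with $Be\le1$. So there are morphisms
$$X\to X_2\to X_1,$$
where $X_1$ is a $\mathbb P^1$-bundle on which $B$ is smooth, the second arrow blows up points of $B$, and the first blows up points off $B$. The fibre components not contracted on $X_2$ are called *initial*. The basis vectors of (3.3) which come from the second arrow form the set
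$$I=\{u:\ \Sigma\cdot u\ \text{is odd}\}.$$

Let $\rho$ be the number of branch points of $B\to C$. By adjunction $K_{X_1}+B=p^*M$ with $\deg M=2g(C)-2+\rho/2$. Hence
$$K+D=p^*M+\sum_t(E_t+D_t),$$
where $E_t$ and $D_t$ are the parts of $K_{X/X_2}$ and $D$ in the fibre over $t$. If $m_v$ is the multiplicity of a component $v$ of this fibre, put
$$\nu_t=\min_v\ \operatorname{ord}_v(E_t+D_t)/m_v .$$
The log pluricanonical forms are the sections of the multiples of $M+\sum\nu_t\,t$. The two types of full fibres have $\nu_t=1$ and $\nu_t=1/2$. So this divisor has degree
$$\delta=-\tfrac12\chi(\Sigma)+\sum_{t\ \text{not full}}\nu_t .\tag{4.1}$$
As there is a full fibre, $\delta=0$ implies $C=\mathbb P^1$. Therefore $\kappa(U)=-\infty,0,1$ according as $\delta$ is negative, zero or positive.

Put $\alpha_v=1+\operatorname{ord}_vE_t$. Initial curves have $\alpha=1$. Blowing up a double point of the fibre adds the pairs $(\alpha,m)$ of the two curves. Blowing up any other point of $v$ gives $(\alpha_v+1,m_v)$.

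Call $v$ *good* if it lies in $D$ and is either initial or born at the intersection of two good curves.

**Lemma 4.1.** *If some initial curve over $t$ is not in $D$, then $\nu_t=0$. Otherwise $\nu_t$ is positive. It is the least of the numbers $\alpha_v/m_v$ for good $v$, and $(\alpha_v-1)/m_v$ for $v\not\subset D$ born at the intersection of two good curves.*

**Proof.** The order of $E_t+D_t$ along $v$ is $\alpha_v$ if $v\subset D$, and $\alpha_v-1$ if not. This gives the first claim, and shows that $\nu_t$ is at most the stated minimum $\nu$. Induction on the blow-ups gives $\alpha_v\ge\nu m_v$ for all $v$, and $\alpha_v-1\ge\nu m_v$ for all $v$ which are not good. ∎

If $t$ is not a branch point, the fibre on $X_2$ is a reduced chain and good curves have $\alpha=m$. Then
$$\nu_t=0\quad\text{or}\quad\tfrac12\le\nu_t\le1,\tag{4.2}$$
and $\nu_t=1$ exactly when a cycle of $G$ passes through this fibre.

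For a vertical curve $v$, let $\bar v$ be the projection of its class to the coordinates in $I$. It is the class of the image of $v$ on $X_2$, modulo the fibre. So $\bar v\ne0$ exactly for the initial curves of fibres which are reducible on $X_2$. The only minimal linear relations among these vectors are the relations
$$\sum m_v\bar v=0,\tag{4.3}$$
one for each such fibre.

**Proof of Theorem 4.1.** Blow up all double points of $G$ and $G'$. Then every non-full fibre with $\nu_t>0$ is reducible on $X_2$. Identify the two closures. The bases (3.3) agree up to order and signs.

*Case 1: $\Sigma=\Sigma'$.* Then $I=I'$. By (4.3) the fibres with $\nu_t>0$ correspond, together with their initial curves and the multiplicities of these.

The other good curves can be found step by step from the lattice. Take a coordinate outside $I$, not used before, which is non-zero on two good curves already found. It is the class of a blow-up at their intersection. The curve born there is the only other one on which this coordinate is non-zero. So it lies in $D$ exactly when a third vertical component of $G$ has this coordinate non-zero.

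This procedure is the same for $X$ and $X'$. By Lemma 4.1 and (4.1), $\delta=\delta'$.

*Case 2: $\Sigma\ne\Sigma'$.* Then both are spheres. So $B=B_0+B_\infty$ consists of two sections, $\delta=-1+\sum\nu_t$, and the class $c$ of $\Sigma$ has support $I$. The same holds for $X'$.

We claim that at most one $\nu_t$ is positive. By symmetry the same is then true for $X'$. So $\delta$ and $\delta'$ are both zero if $G$ has a cycle and both negative otherwise, which finishes the proof.

Suppose that two fibres have $\nu_t>0$. In each of them the initial curves $v_0,\dots,v_r$, $r\ge1$, lie in $G$. The coordinates $u_1,\dots,u_r\in I$ of this fibre are such that $u_i$ is non-zero on exactly $v_{i-1}$ and $v_i$ among the vertical curves of $X$.

Now orient all curves by $X'$. Contract each fibre of $X'$ to its component meeting $B'_0$, and use the resulting exceptional classes as basis. A vertical curve of $X'$ has at most one coordinate $+1$, its *head*. Its other non-zero coordinates are $-1$, its *tails*. Distinct curves have distinct heads. The curve $c$ is vertical in $X'$.

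One of our two fibres has the following properties: all the $u_i$ are tails of $c$, and no $v_i$ is $\Sigma'$. If $c$ has no head, take a fibre not containing $\Sigma'$. If $c$ has a head, take a fibre not containing that coordinate. Here $\Sigma'=v_i$ is impossible. Indeed $B'_\infty u$ is 1 or 0 according as $u$ is or is not in the support of $\Sigma'$. That support would contain a tail of $c$ but not its head, giving $B'_\infty c<0$.

So all $v_i$ are vertical in $X'$, and $v_ic\ge0$. The inequality for $v_0$ shows that $u_1$ is the head of $v_0$. Then $u_1$ is a tail of $v_1$, so $u_2$ is the head of $v_1$, and so on. Finally $u_r$ is a tail of $v_r$, and $v_rc=-1$. This contradiction proves the claim. ∎

**Theorem 4.2.** *If $U$ and $U'$ have diffeomorphic cores, then $\operatorname{vol}(U)=\operatorname{vol}(U')$. If no end is exceptional, then also $\kappa(U)=\kappa(U')$.*

**Proof.** We may assume $\kappa(U)\ge0$. Let no end be exceptional. By Lemma 3.1 and Theorem 3.1 both surfaces have normal closures. By Lemma 2.1 these become diffeomorphic pairs after blow-ups. A projective closure has $b_2^+>0$ and a folded one has $b_2^+=0$. So they are of the same kind, and Theorem 1.1 or Theorem 4.1 applies.

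If some end is exceptional, both volumes vanish. Otherwise Lemma 3.1 would make the corresponding curve negative definite. ∎

## 5. Exceptional ends

We now finish the proof of Theorem 0.1. Assume that $\kappa(U)>\kappa(U')$. Then the ends are irreducible, some end is exceptional, and $\kappa(U)\le1$. Take normal closures of both surfaces.

Write $D=D_e+D_n$, where $D_e$ consists of the connected components with exceptional ends, and put $V=X\setminus D_e$. By Lemma 2.1, after blow-ups on $D_n$ and $D_n'$, the cores of $V$ and $V'$ are diffeomorphic, with $D_n$ going to $D'_n$. For an exceptional end $Y$ put
$$r(Y)=\operatorname{rank}\,\big(H_2(Y)\to H_2(V)\big).$$

By the Hodge index theorem there are two possibilities for $D_e$, and likewise for $D_e'$.

*All components of $D_e$ are semidefinite.* They are unipotent or additive. Their null vectors are non-zero in $H_2(X)$, so $r(Y)\ge1$.

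*$D_e$ is connected and big.* Then $\kappa\le0$ by Lemma 3.1. The image of $H_2(Y)$ is rationally the kernel of $H_2(V)\to H_2(X)$. This is the cokernel of the injection $H^1(X)\to H^1(D_e)$. So
$$r(Y)=b_1(D_e)-2q(X),\qquad b_1(Y)=b_1(D_e)+\operatorname{corank}D_e.\tag{5.1}$$
If $b_1(D_e)>0$, the list (a)–(f) shows that $D_e$ contracts to an elliptic curve or to a cycle of rational curves. Indeed a folded torus comes from two smooth full fibres, and a folded Klein bottle from one smooth full fibre or two forks. If $r(Y)>0$, it follows that $q=0$, that $K+D_e$ is effective, and that $\kappa=0$.

**Lemma 5.1.** *Every exceptional end has $r(Y)>0$.*

**Proof.** Otherwise $D_e$ and $D'_e$ are big, $\kappa(U)=0$ and $\kappa(U')=-\infty$.

If $b_1(Y)\ge2$, then by the list and (5.1) both curves contract to elliptic curves of positive square. Lemma 2.1 and Theorem 1.1 give a contradiction.

If $b_1(Y)=1$, then by (5.1) we have $q(X')=0$ and the form of $D'_e$ is degenerate. So $U'$ has a non-constant invertible function. After blow-ups, its Stein factorization is a fibration with at least two full fibres. The general fibre in $U'$ is neither $\mathbb P^1$ nor $\mathbb A^1$, by (3.2) and the irreducibility of the ends. Kawamata's inequality $\kappa(U')\ge\kappa(\text{fibre})+\kappa(\text{base})$ [Ka 1] now gives $\kappa(U')\ge0$.

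If $b_1(Y)=0$, both closures are folded and of type (f). Contract to that form, and let $v_0,v_1$ be the twigs. We have $B^2=4$ on $X_1$, so $\Sigma$ has weight $2-|I|$ and $|I|=3$. Each $v_i$ has one non-zero coordinate in $I$ and one outside. Their supports are equal or disjoint. The lattice $H_2(V)/\text{torsion}$ is
$$L=\{x\in H_2(Z):\ xv_0=xv_1=0,\ x\Sigma\ \text{even}\}.$$
Let $L_0$ be the orthogonal complement of the $(-1)$-vectors of $L$. By (4.3), some $\nu_t$ is positive exactly when the non-zero projections $\bar v$ of the vertical components of $G$ are dependent.

If the supports are equal, $L_0$ has rank 2 and $\bar v_0=\pm\bar v_1$. If they are disjoint, the projection identifies $L_0$ with
$$\{(a,b,c)\in\mathbb Z^3:\ a+b+c\ \text{even}\},\qquad x^2=-(2a^2+2b^2+c^2),$$
where $\pm\bar v_0$ and $\pm\bar v_1$ are the first two coordinate vectors. The curves of $D_n$ have coordinates in $\{0,\pm1\}$. So dependence means that one of them has $L_0$-part of square $-4$, or that two have $L_0$-parts of square $-3$.

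These conditions depend only on $(V,D_n)$. Since $\delta=-\frac12+\sum\nu_t=0$, they hold. Hence $X'$ has a non-full fibre with $\nu'_t>0$.

Suppose that $t$ is a branch point. The fibre is then blown up at least twice on $B'$ and contains just one twig. The other twig uses the third coordinate of $I'$. So the fibre is $(-2,-1,-2)$ on $X'_2$, with the twig in the middle. Both double points must be blown up to separate the twig from the other initial curves, which makes its weight $\le-3$. This is false. So (4.2) applies and $\delta'\ge0$, a contradiction. ∎

**Lemma 5.2.** *Suppose that $D_e$ and $D'_e$ are both semidefinite. Then some unipotent end is not a 3-torus with $r=1$. Moreover there are no additive ends, and $K'+D'_e$ is effective.*

**Proof.** Let $Y$ be a 3-torus with $r(Y)=1$. The kernel of $H_2(Y;\mathbb Q)\to H_2(V;\mathbb Q)$ is then spanned by the tori containing the meridian of the elliptic curve. So the meridians for $X$ and $X'$ agree up to sign, and the diffeomorphism extends over $T^2\times D^2$. It extends over additive components by Lemma 2.1. The first claim now follows from Theorem 1.1.

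Let $D'_u$ be the unipotent part of $D'_e$. By the first claim, either $D'_u$ contains a cycle or $H_2(V';\mathbb Q)\to H_2(X';\mathbb Q)$ is not injective. In both cases $H^1(\mathcal O_{X'})\to H^1(\mathcal O_{D'_u})$ is not onto, so $K'+D'_u$ is effective. An additive component supports a non-zero nef divisor and would give $\kappa(U')\ge1$. ∎

Suppose that $D_e$ is big. Then $\kappa(U)=0$ and $\kappa(U')=-\infty$, so $D'_e$ is semidefinite. It is not a cycle, since a cycle makes $K'+D'$ effective. Hence $Y$ is not a circle bundle of positive Euler number over the torus, and $D_e$ is not an elliptic curve. So $D_e$ is a cycle. This is the exception in Theorem 0.1.

If $D_e$ is semidefinite, Lemmas 5.1 and 5.2 leave only the following case.

**Lemma 5.3.** *It is impossible that $\kappa(U)=1$, $\kappa(U')=0$, $D'_e$ is a disjoint union of elliptic curves and cycles, and $K'+D'_e$ is effective.*

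**Proof.** Let $E(k)$ be the simply connected minimal elliptic fibration with Euler number $12k$ and no multiple fibres. We shall form one closed manifold from each surface and compare basic classes.

*The manifold $M$.* By Lemma 3.1 the $s$ components of $D_e$ are full fibres of the fibration defined by $P$. Hence $D$ is vertical and this fibration is elliptic. Take $D_e$ minimal. For a unipotent end let $T_i$ be the corresponding component of $D_e$. For an additive end let it be a nearby smooth fibre.

The positive part $P^+$ of $K+\sum T_i+D_n$ is a positive multiple of the fibre, and the negative part is disjoint from the $T_i$. By Lemma 1.1,
$$P^+=K+\sum T_i+\Theta_n-\sum b_je_j,$$
where $\Theta_n\le D_n$ and the $e_j$ are represented by spheres away from the $T_i$.

Smooth each cycle among the $T_i$ to a symplectic torus. Let $(M,\omega)$ be the symplectic sum [G] of $X$ with a copy of $E(1)$ along each $T_i$. On $E(1)$ the fibre is anticanonical. So the numbers $K_M^2$ and $K_M\omega$, and the products of $K_M$ with cycles away from the tori, are computed by $K+\sum T_i$. Thus
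$$Q=K_M+\Theta_n-\sum b_je_j\quad\text{satisfies}\quad Q^2=0,\quad Q\omega>0.\tag{5.2}$$

*Independence of gluing.* Every diffeomorphism of the boundary of $E(1)\setminus\operatorname{int}\mathcal N(\text{fibre})$ extends to the interior [G-S, Theorem 8.3.11]. So at a toral end $M$ does not depend on how the end was filled.

The same holds for an end of type $I_n$, $n\geq1$. The cobordism $W=\mathcal N(I_n)\setminus\operatorname{int}\mathcal N(T_i)$ has a semifree circle action rotating the vanishing cycles. Its quotient is $T^2\times[0,1]$, and it has $n$ fixed points of weights $(1,-1)$. A diffeomorphism of $Y$ may be assumed to preserve the circle fibration. It then extends to the quotient, permuting the marked points, and lifts to $W$ because the Euler classes agree.

The same $W$ arises from an elliptic curve of square $n$: blow up $n$ of its points and remove a neighbourhood of the strict transform.

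*The manifold $M_0$.* If $K'+D'_e\not\sim0$, its negative definite support contains a $(-1)$-curve disjoint from $D'_e$. Contracting such curves, we reach $X_0$ with $K_{X_0}+D'_e\sim0$. Since $P'=0$, the contracted curves and the components of $D'_n$ span a negative definite space $\Lambda$.

We claim that $M$ is the blow-up of a symplectic manifold $M_0$ with $K_{M_0}\omega_0=0$ and $b_2^+>1$.

Let $D'_e$ be semidefinite or an elliptic curve. In the second case first blow up points on it to make its square zero. Let $M_0$ be the sum of $X_0$ with $s$ copies of $E(1)$ along the corresponding tori. Then $K_{M_0}\omega_0=0$, and $M$ is a blow-up of $M_0$ by the independence of gluing. The surface $X_0$ is rational or ruled, and its anticanonical curve is not vertical. So $H^1(\mathcal O_{X_0})\to H^1(\mathcal O_{D'_e})$ is injective; it is not onto, whence $q<s$. Therefore $b_2^+(M_0)\ge2(1-q+s)-1\ge3$.

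Let $D'_e$ be a big cycle. After blow-ups at its double points, $X_0$ is obtained from a toric surface by blowing up smooth points of the boundary [G-H-K, Proposition 1.3]. So the core of $V_0=X_0\setminus D'_e$ is a genus one Lefschetz fibration over a disc, with one singular fibre for each such blow-up [Sy].

If there are none, then $V_0=(\mathbb C^*)^2$ and $D'_n$ is contracted on $X_0$. Repeating the same blow-ups on $E\times\mathbb C$, for an elliptic curve $E$, we get a surface with the same core as $U'$ and with $\kappa=-\infty$. Its only exceptional end is a 3-torus with $r=1$, contrary to Lemma 5.2.

Otherwise fill the end of $V_0$ with the neighbourhood of the Kodaira fibre corresponding to $D_e$, by a fibre-preserving map. For an additive end the given gluing is of this kind, since $b_1(Y)=1$. For a unipotent end we are free to change the gluing. A Kodaira fibre deforms into nodal fibres, so we get a genus one Lefschetz fibration over the sphere. It is some $E(k)$ [Mo], and $k=1$ because $b_2^+(V_0)=0$. So we can take for $M_0$ the K3 surface $E(2)$. If $D_e$ is a blow-up of the Kodaira fibre, we add its exceptional classes to $\Lambda$, which stays negative definite. The claim is proved.

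*Comparison.* By Taubes [Ta], the canonical class of a symplectic manifold with $b_2^+>1$ is a basic class. If it has area zero, then zero is the only basic class in real cohomology. By the blow-up formula [F-S], all basic classes of $M$ therefore lie in $\Lambda$. These include $K_M$ and its reflections $K_M-2e_j$. Hence $Q\in\Lambda$, which contradicts (5.2). ∎

This completes the proof of Theorem 0.1.

## 6. Applications

For $D=D'=\emptyset$, Theorem 0.1 is the oriented Van de Ven conjecture for projective surfaces. It contains Theorems 5.1–5.3 of [Ty]: a diffeomorphism onto $\mathbb{CP}^2$ must preserve orientation, and $F_1$ and $S^2\times S^2$ admit orientation-reversing self-maps. Now we can allow singularities.

**Theorem 6.1.** *Let $S$ be a normal projective surface with arbitrary singularities. Every smooth quasi-projective surface whose core is diffeomorphic to that of $S_{reg}$ has the same logarithmic Kodaira dimension and volume as $S_{reg}$. In particular, among log canonical projective surfaces, the Kodaira dimension and the volume of $K_S$ are determined by the core of $S_{reg}$.*

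**Proof.** The ends are links of singularities, so none is exceptional and Theorem 4.2 applies. In the log canonical case $H^0(S,mK_S)=H^0(X,m(K+D))$ for divisible $m$. ∎

**Theorem 6.2.** *If a projective surface $S$ with quotient singularities is diffeomorphic as an orbifold to a weighted projective plane, then $-K_S$ is ample.*

**Proof.** By Theorem 6.1, $\kappa(S,K_S)=-\infty$. As $b_2(S)=1$ and $b_1(S)=0$, the class $K_S$ is ample, torsion or anti-ample, and only the last is possible. ∎

Finally we show that Theorem 0.1 is sharp in two respects.

**Remarks.** 1) The surfaces $(\mathbb C^*)^2$ and $E\times\mathbb C$ both have core $T^2\times D^2$, and they have $\kappa=0$ and $\kappa=-\infty$. The diffeomorphism can be chosen to commute with inversion in the two groups. Remove the four fixed points and divide by inversion. This gives a second pair with $\kappa=0$ and $\kappa=-\infty$, in which the end at infinity has type $I_0^*$. So both the elliptic and the additive alternative of the exception occur.

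2) The plurigenera of compact surfaces are smooth invariants [F-M], but the logarithmic plurigenera are not. Let $C_1$ be a sphere with three punctures and $C_2$ an elliptic curve with one. The cores of $C_1\times\mathbb C^*$ and $C_2\times\mathbb C^*$ are both the product of a circle and a handlebody of genus two. Yet $h^0(K+D)$ is 2 for the first surface and 1 for the second.

## Reference

[B-O] M. Boileau, J.-P. Otal, "Scindements de Heegaard et groupe des homéotopies des petites variétés de Seifert", Invent. Math. 106 (1991).

[Br] R. Brussee, "The canonical class and the $C^\infty$ properties of Kähler surfaces", New York J. Math. 2 (1996).

[F-S] R. Fintushel, R. Stern, "Immersed spheres in 4-manifolds and the immersed Thom conjecture", Turkish J. Math. 19 (1995).

[F-M] R. Friedman, J. Morgan, "Algebraic surfaces and Seiberg–Witten invariants", J. Algebraic Geom. 6 (1997).

[F-Q] R. Friedman, Z. Qin, "On complex surfaces diffeomorphic to rational surfaces", Invent. Math. 120 (1995).

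[Fu] T. Fujita, "Fractionally logarithmic canonical rings of algebraic surfaces", J. Fac. Sci. Univ. Tokyo 30 (1984).

[G] R. Gompf, "A new construction of symplectic manifolds", Ann. of Math. 142 (1995).

[G-S] R. Gompf, A. Stipsicz, "4-manifolds and Kirby calculus", AMS, 1999.

[G-H-K] M. Gross, P. Hacking, S. Keel, "Mirror symmetry for log Calabi–Yau surfaces I", Publ. Math. IHÉS 122 (2015).

[J] W. Jaco, "Lectures on three-manifold topology", AMS, 1980.

[Ka 1] Y. Kawamata, "Addition formula of logarithmic Kodaira dimensions for morphisms of relative dimension one", Proc. Int. Symp. Algebraic Geometry, Kyoto, 1977.

[Ka 2] Y. Kawamata, "On the classification of non-complete algebraic surfaces", Springer LNM 732 (1979).

[L-N] T.-J. Li, S. Ning, "Symplectic log Kodaira dimension $-\infty$, affine-ruledness and unicuspidal rational curves", arXiv:2501.14668.

[L-Z] T.-J. Li, W. Zhang, "Additivity and relative Kodaira dimensions", Geometry and Analysis 2, Adv. Lect. Math. 18 (2011).

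[McC] D. McCullough, "Isometries of elliptic 3-manifolds", J. London Math. Soc. 65 (2002).

[McL] M. McLean, "On the symplectic invariance of log Kodaira dimension", arXiv:1211.2034.

[Mo] B. Moishezon, "Complex surfaces and connected sums of complex projective planes", Springer LNM 603 (1977).

[Mu] D. Mumford, "The topology of normal singularities of an algebraic surface and a criterion for simplicity", Publ. Math. IHÉS 9 (1961).

[N] W. Neumann, "A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves", Trans. AMS 268 (1981).

[O-T] C. Okonek, A. Teleman, "Seiberg–Witten invariants for manifolds with $b_+=1$, and the universal wall crossing formula", Internat. J. Math. 7 (1996).

[P] V. Pidstrigach, "Some glueing formulas for spin polynomials and a proof of the Van de Ven conjecture", alg-geom/9406007.

[PP] P. Popescu-Pampu, "The geometry of continued fractions and the topology of surface singularities", math/0506432, Theorem 9.7.

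[Sc] P. Scott, "The geometries of 3-manifolds", Bull. London Math. Soc. 15 (1983); "Homotopy implies isotopy for some Seifert fibre spaces", Topology 24 (1985).

[Sy] M. Symington, "Four dimensions from two in symplectic topology", Proc. Sympos. Pure Math. 71 (2003).

[Ta] C. Taubes, "The Seiberg–Witten invariants and symplectic forms", Math. Res. Lett. 1 (1994); "More constraints on symplectic forms from Seiberg–Witten invariants", ibid. 2 (1995).

[Ty] A. Tyurin, "The simple method of distinguishing the underlying differentiable structures of algebraic surfaces", alg-geom/9210003.

[Wa] F. Waldhausen, "Eine Klasse von 3-dimensionalen Mannigfaltigkeiten I, II", Invent. Math. 3, 4 (1967); "On irreducible 3-manifolds which are sufficiently large", Ann. of Math. 87 (1968).

[Wi] E. Witten, "Monopoles and four-manifolds", Math. Res. Lett. 1 (1994).
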